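# Universality of the inviscid stochastic Burgers equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the vanishing viscosity limit of scalar equations of Burgers type on the line, driven by additive space–time white noise of fixed strength. For every uniformly convex flux with bounded second derivative, the solutions, seen in a suitable moving frame, approach those of the inviscid equation with a *quadratic* flux. Only one number survives of the original nonlinearity. Equivalently, all these equations have the same large-scale limit, with no weak coupling assumption. The proof rests on a Liouville theorem for the limiting variational problem, in which the scale plays the role of time.

## 1. Introduction

The subject of this article is the stochastic PDE

$$\partial_tu=\nu\,\partial_x^2u+\partial_xG(u)+\xi,\qquad x\in\mathbf R,\tag{1.1}$$

where $u$ is real-valued and $\xi$ is space–time white noise. Hairer and Maas [13], confirming a prediction of [16], showed that the roughness of $u$ makes (1.1) sensitive to approximation. At fixed $\nu$, a one-sided discretization of $G'(u)\partial_xu$ produces the additional term $-G''(u)/4\nu$; see also [14].

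We ask what happens when the viscosity itself is regarded as the approximation and is removed. For spatially smooth noise, the limit is the entropy solution with flux $G$ [4, 7]. For white noise, we show that the entire nonlinearity is replaced. For example, the three fluxes

$$\tfrac12u^2,\qquad \tfrac12u^2+\tfrac12\cos u,\qquad \tfrac12u^2+(1+u^2)^{3/4}$$

give the same limit in probability as $\nu\to0$.

**Remark 1.1.** If $u$ solves (1.1) with viscosity $1$, then $u(t/\nu,x/\nu)$ solves it with viscosity $\nu$. Our result therefore describes the large-scale behavior of one fixed equation, in the scaling predicted by renormalization group arguments [9, 19]. It is a statement of strong universality, in contrast with weak universality results such as [15], where the nonlinearity is tuned with the scale. For the corresponding problem in the KPZ class, see [1] and the recent announcements reported in [23].

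**Remark 1.2.** The closest earlier results concern curves that minimize the Dirichlet energy in a Brownian potential, a time-discrete version of the inviscid problem with quadratic $G$. Otto, Palmieri and Wagner [21] proved tightness of the minimizers and identified the logarithmic growth of the energy. See also [3, 5, 20], and [6, 18] for the origin of the logarithm. The quadratic problem has an exact Galilean symmetry. For general $G$ there is none, and our main task is to show that it appears in the limit.

### 1.1. Statement of the main result

**Assumption 1.3.** The flux is $C^2$ and $\kappa\le G''\le\kappa^{-1}$ for some $\kappa>0$. The initial condition $u_0$ is bounded and measurable.

The solution of (1.1) on the line is understood as the limit of classical solutions when the noise is mollified and cut off. Section 5.3 gives a formula for it. We write $u_\nu\to u$ if $x\mapsto\int_0^x(u_\nu-u)$ tends to zero locally uniformly, in probability.

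**Theorem 1.4.** *Let $t>0$ be a dyadic rational.*

1. *If $G(u)=\lambda u^2/2$, the solution of (1.1) at time $t$ converges as $\nu\to0$ to a limit $U^\lambda(t)$.*
2. *Under Assumption 1.3 there are constants $b_\nu$ and $\lambda_\nu$, depending only on $G$ and $\nu$, with $\lambda_\nu$ bounded away from $0$ and $\infty$, such that the solution of*
$$\partial_tu_\nu=\nu\,\partial_x^2u_\nu+\partial_x\big(G(u_\nu)-b_\nu u_\nu\big)+\xi,\qquad u_\nu(0)=u_0,$$
*satisfies $u_\nu(t)-U^{\lambda_\nu}(t)\to0$.*
3. *If $G$ is even, one can take $b_\nu=0$. If $G(u)/u^2\to\lambda/2$ as $|u|\to\infty$, one can take $\lambda_\nu=\lambda$.*

In law, the term $b_\nu$ is a change of frame. Part 1 is a by-product of the proof, whose purpose is parts 2 and 3. We obtain no rate of convergence.

Section 2 introduces the limiting objects and reduces Theorem 1.4 to statements about them. Section 3 contains the a priori bounds, and Section 4 proves the Liouville theorem. Section 5 identifies the limit.

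## 2. Proof of the main result

The Lagrangian $L(v)=\sup_p(-pv-G(p))$ belongs to the class $\mathbb L$ of functions with $\kappa\le L''\le\kappa^{-1}$. Constants, including those implicit in $\lesssim$, are uniform over $\mathbb L$.

For $I=[s,t]$, let $\ell$ be the affine path (the *chord*) from $(s,y)$ to $(t,x)$, and set
$$W_I(y,x)=\int_I\int_0^{\ell(r)}\xi(r,z)\,dz\,dr .$$
Let $\varepsilon$ be a power of $2$. In the *polygonal model* with step $\varepsilon$, paths $\gamma$ are affine between consecutive multiples of $\varepsilon$. Their weight $H(\gamma)$ is the sum of $W$ over their edges, minus $\int L(\dot\gamma)$. For a dyadic interval $I$ with $|I|\ge\varepsilon$, let $\mathcal L_I(y,x)$ be the largest weight of a path over $I$ from $y$ to $x$. Maximizers are called *geodesics*, and $\mathcal L_I(y,x)-H(\gamma)$ is the *deficit* of $\gamma$. If $I',I''$ are the halves of $I$, then

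$$\mathcal L_I(y,x)=\max_z\big(\mathcal L_{I'}(y,z)+\mathcal L_{I''}(z,x)\big).\tag{2.1}$$

With $r=|I|$ and $v=(x-y)/r$, define the mean and the fluctuation by

$$m_r(v)=-r^{-1}\mathbb E\mathcal L_I(y,x),\qquad \Delta_I(y,x)=\mathcal L_I(y,x)-W_I(y,x)+r\,m_r(v).$$

We use two symmetries throughout. First, in the coordinates

$$(t,x)\mapsto(t_0+rt,\ x_0+rx+rwt),\tag{2.2}$$

$r^{-1}\mathcal L$ becomes the model with step $\varepsilon/r$ and Lagrangian $L(\cdot+w)$, driven by another white noise. This holds up to a centered additive term that depends on neither the path nor $L$. Second, adding an affine function to $L$ adds $c_1|I|+c_2(x-y)$ to $\mathcal L_I(y,x)$. We call this an *affine correction*; it changes neither $\Delta$ nor the geodesics. A family of models is *normalized* if $m_1(0)$ and $m_1(1)$ are bounded on it.

**Definition 2.1.** A *polygonal limit* is a locally uniform limit in probability of polygonal models with $\varepsilon_n\to0$ and $L_n\in\mathbb L$. A *landscape* is a family of random continuous functions $\mathcal L_I$, indexed by the dyadic intervals, such that:

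- (2.1) holds;
- $\mathcal L_I$ is a function of the noise in $I\times\mathbf R$;
- $\mathcal L_I-W_I$ commutes with translations in space, and with translations in time by multiples of $|I|$;
- $|\mathcal L_I-\mathcal L^0_I|\le C_*|I|$ for all $I$ and some polygonal limit $\mathcal L^0$.

Here $C_*=C_*(\kappa)$ is the constant of Lemma 5.2. A geodesic of a landscape is a function on dyadic times that attains (2.1) at every bisection. The weight of a path along a dyadic partition is the sum of the corresponding $\mathcal L_J$.

The core of the article is the following Liouville theorem.

**Theorem 2.2.** *Let $\mathcal L,\mathcal L'$ be landscapes driven by the same noise, with $\sup_{r,v}|m_r(v)-m'_r(v)|<\infty$. Then $\mathcal L_I'-\mathcal L_I=c|I|$ for a deterministic constant $c$.*

It leads to a classification of the polygonal limits.

**Theorem 2.3.** *For $\lambda>0$ and suitable constants $c_\varepsilon$, the polygonal models with $L(v)=v^2/2\lambda+c_\varepsilon$ converge to a limit $\mathcal B^\lambda$. Its mean is*
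$$m_r(v)=\frac{v^2}{2\lambda}-a\lambda^{1/3}\log_2r,$$
*where $a>0$ is universal. Every polygonal limit is an affine correction of some $\mathcal B^\lambda$, with $\lambda$ in a compact subset of $(0,\infty)$ depending only on $\kappa$.*

Set $T_I^\lambda f(x)=\max_y(f(y)+\mathcal B_I^\lambda(y,x))$, and define $T^\lambda_{[0,t]}$ for dyadic $t$ by composition. With $h_0(x)=\int_0^xu_0$, the limit in Theorem 1.4 is
$$U^\lambda(t)=\partial_xT^\lambda_{[0,t]}h_0 .$$

**Proof of Theorem 1.4.** Choose $\varepsilon\le\nu<2\varepsilon$. Replacing $G$ by $G-b\,u+c$ replaces $L$ by $L(\cdot-b)-c$. We choose $b=b_\nu$ and $c$ so that, in the polygonal model with step $\varepsilon$, the function $m_1$ has its minimum at $0$ and vanishes there. If $G$ is even, we take $b_\nu=0$ and only require $m_1(0)=0$. In both cases the models are normalized, by Proposition 3.4. For small $\nu$, set $1/\lambda_\nu=m_1(1)+m_1(-1)$.

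Take any sequence $\nu\to0$. By Lemma 3.5 and Theorem 2.3, along a subsequence the models converge to some $\mathcal B^\lambda$, and then $\lambda_\nu\to\lambda$. The same two results give $\mathcal B^{\lambda_\nu}\to\mathcal B^\lambda$. Hence $U^{\lambda_\nu}(t)\to U^\lambda(t)$, by (3.6).

By Proposition 5.3, along a further subsequence the viscous equation converges to the evolution defined by a landscape $\mathcal K$ with $|\mathcal K_I-\mathcal B_I^\lambda|\le C_*|I|$. Theorem 2.2 gives $\mathcal K_I=\mathcal B_I^\lambda+c|I|$, and the constant disappears on differentiating in $x$. This proves parts 1 and 2 and the first claim in part 3. The last claim is Proposition 5.1. ∎

**Remark 2.4.** The dyadic decomposition of paths follows [18, 21]. Two devices are adapted from the work of Gwynne and Miller on Liouville quantum gravity [11, 12]: measurability via the Efron–Stein inequality, and forcing a geodesic through a prescribed configuration by a Cameron–Martin shift. The recurrence argument is of Lamperti's type [17]. For standard facts about Gaussian measures, see [2].

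## 3. A priori bounds

### 3.1. The smallest scale

Here $\varepsilon=1$ and $I=[0,N]$. For $\mathbf x=(x_0,\dots,x_N)$ we write $q_k=x_{k+1}-2x_k+x_{k-1}$.

**Lemma 3.1.** *For each $\mathbf j\in\mathbf Z^{N+1}$, let $M_0(\mathbf j),\dots,M_{N-1}(\mathbf j)\ge0$ be independent, with a uniformly bounded exponential moment. There is $\Xi\ge0$ with $\mathbb E\Xi\lesssim1$ such that, for all $\mathbf x$,*
$$\sum_kM_k(\lfloor\mathbf x\rfloor)\lesssim N_*+\sum_k|q_k|,\qquad N_*:=N+\Xi+\log(2+|x_0|+|x_N|).$$

**Proof.** An integer sequence is determined by its endpoints and its second differences. So, for small $c$ and large $C$, the sum
$$\sum_{\mathbf j}(2+|j_0|+|j_N|)^{-3}\exp\Big(c\sum M_k(\mathbf j)-\sum|q_k(\mathbf j)|-CN\Big)$$
has bounded expectation. Let $\Xi$ be the positive part of its logarithm. ∎

**Lemma 3.2.** *A path with deficit $d$ satisfies $\sum q_k^2\lesssim d+N_*$. Moreover, for every step $\varepsilon$ and every $r\ge\varepsilon$,*
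$$0\le m_r-m_{2r}\le C.\tag{3.1}$$

**Proof.** Write $W_k=W_{[k,k+1]}$ and apply Lemma 3.1 to
$$M_k=\sup_{y,x}\big(|W_k(y,x)-W_k(j_k,j_{k+1})|-|y-j_k|-|x-j_{k+1}|\big).$$
Move each odd vertex to the midpoint of its neighbors. This lowers $\int L(\dot\gamma)$ by at least $\frac\kappa4\sum_{k\text{ odd}}q_k^2$, and changes the noise term by at most $C(N_*+\sum|q_k|)$. The weight cannot increase by more than $d$. Together with the same bound for even vertices, this gives the first claim.

Straightening the odd vertices of a geodesic therefore costs at most $CN_*$, and produces a path with step $2$. By (2.2) we may take $x_0=x_N=0$. Hence doubling the step increases $m_{2r}$ by an amount in $[0,C]$. By scaling, it turns $m_{2r}$ into $m_r$. ∎

### 3.2. Bounds at all scales

Write $D_r(v,w)=m_r(v+w)+m_r(v-w)-2m_r(v)$. By (2.2), in a polygonal model $m_r(v)$ is the expectation of an infimum of functions of $v$ with second derivative at most $\kappa^{-1}$. Hence $v^2/2\kappa-m_r(v)$ is convex. The main issue is a lower bound

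$$D_r(v,w)\ge(w/2R)^2\qquad\text{for }|w|\ge R,\tag{3.2}$$

with some $R\ge1$. We first derive its consequences.

Let $Y\ge1$ be the smallest number such that, for all dyadic $J\subset[0,1]$ and all endpoints,
$$|\Delta_J(y,x)|+\frac{|W_J(y',x')-W_J(y,x)|}{\rho^{1/3}+\rho^{2/3}}\le Y|J|^{9/10}(1+|y|+|x|)^{1/10},$$
where $\rho=(|y-y'|+|x-x'|)/|J|$.

**Lemma 3.3.** *Assume (3.2) for $r\le1$. Let $\gamma$ be a path over a dyadic $I\subset[0,1]$, from $y$ to $x$, with deficit $d$, and let $\Gamma=1+\sup|\gamma|$. For each dyadic $J\subset I$, the slopes of $\gamma$ on the halves of $J$ differ from its slope on $J$ by at most*
$$C\big(R^2Y(\Gamma/|J|)^{1/10}+R\sqrt{d/|J|}\big).$$
*Consequently,*
$$\sup|\gamma-\ell|\lesssim R^2Y\Gamma^{1/10}|I|^{9/10}+R\sqrt{d|I|},\qquad\Gamma\lesssim|x|+|y|+(R^2Y)^{10/9}+R\sqrt d.\tag{3.3}$$
*For normalized models and bounded endpoints, moving an endpoint by $\delta\le1$ changes $\mathcal L_{[0,1]}$ and $\Delta_{[0,1]}$ by at most*
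$$C(RY)^{10}\delta^{1/3}.\tag{3.4}$$

**Proof.** Let the slopes on the halves be $v\pm w$. Comparison with the path through the midpoint of the chord gives
$$\tfrac12|J|D_{|J|/2}(v,w)\le d+CY|J|(\Gamma/|J|)^{1/10}(1+|w|).$$
This proves the first bound, and (3.3) follows by summing over the scales.

By (3.2), the second differences of the convex function $v^2/2\kappa-m_r$ are $\lesssim R^2+w^2$. With (3.1), this bounds both $|m_r|$ and its Lipschitz constant near $v$ by $C(R^2(1+v^2)+\log(1/r))$. Take a geodesic and a dyadic $r\asymp\delta\vee\varepsilon$, and redirect its first or last piece of length $r$ to the new endpoint. That piece has slope $\lesssim(R^2Y)^{10/9}r^{-1/10}$. The definition of $Y$ now gives (3.4), using that $\Delta_J=0$ when $|J|=\varepsilon$. ∎

**Proposition 3.4.** *All polygonal models and landscapes satisfy*
$$|m_r-m_{2r}|\le C,\qquad cw^2-C\le D_r(v,w)\le C(1+w^2),\qquad\|Y\|_{L^p}\le Cp^2\quad(p\ge1).\tag{3.5}$$

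**Proof.** It suffices to treat polygonal models. Fix $n$, and set
$$A_p=2+\sup_{L\in\mathbb L,\ 2^{-n}\le\varepsilon\le1}\Big\|\sup_{[0,1]^2}|\Delta_{[0,1]}|\Big\|_{L^p},\qquad A=A_{1000}.$$
These numbers are finite, because there are at most $2^n$ vertices and $L''\ge\kappa$. Cover the endpoints for each $J$ by squares of side $|J|$. A union bound and (2.2) give $\|Y\|_{L^p}\lesssim A_p+\sqrt p$ for $p\ge100$.

*Step 1.* Let $g_J=\mathcal L_J(0,0)-\mathcal L_{J'}(0,0)-\mathcal L_{J''}(0,0)\ge0$, where $J',J''$ are the halves of $J$. Then
$$\Delta_{[0,1]}(0,0)=\sum_{J}(g_J-\mathbb Eg_J).$$
The terms with $|J|=2^{-j}$ are independent and have $L^2$ norm $\lesssim A|J|$. Also $\mathbb Eg_J\lesssim|J|$ by (3.1). Their sum therefore has $L^1$ norm $\lesssim\min(1,A2^{-j/2})$. It follows that $\mathbb E|\Delta_J(y,x)|\lesssim|J|\log A$ for all $J\subset[0,1]$ and all $y,x$.

*Step 2.* By (2.2), take $v=0$, and let $w>0$. Put $H_\pm=\mathcal L_{[0,r]}(0,\pm wr)+\mathcal L_{[r,2r]}(\pm wr,0)$. Since $\mathbb E\max(H_+,H_-)\le-2r\,m_{2r}(0)$, the bound (3.1) gives
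$$rD_r(0,w)\ge\tfrac12\mathbb E|H_+-H_-|-Cr.$$
The difference $H_+-H_-$ consists of four terms $\Delta$ and the integral of $\xi$ over a rhombus of area $2wr^2$. Hence $D_r(v,w)\ge c\sqrt w-C\log A\ge1$ for $w\ge R:=C\log^2A$. A second difference with increment $kw$ is a sum of $k^2$ second differences with increment $w$. So (3.2) holds with this $R$.

*Step 3.* We use the Gaussian inequality $\|F-\mathbb EF\|_{L^p}\lesssim\sqrt p\,\big\||DF|\big\|_{L^p}$ for $p\ge2$ [22], where $D$ is the Malliavin derivative. For $F=\Delta(y,x)$, the quantity $|DF|^2$ is at most the area between a geodesic and its chord. By (3.3), this is $\lesssim(R^2Y)^{10/9}$. A grid of mesh $\delta=(RA)^{-30}$ and (3.4) then give
$$\mathbb E\sup_{[0,1]^2}|\Delta|\lesssim\delta^{-1/500}(R^2A)^{5/9}+1\lesssim A^{2/3}.$$
Applying the same Gaussian inequality to the supremum, we obtain
$$A_p\lesssim A^{2/3}+\sqrt p\,\big(R^2(A_p+\sqrt p)\big)^{5/9}.$$
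For $p=1000$ this bounds $A$, and hence $R$, independently of $n$. For general $p$ it gives $A_p\lesssim p^2$. ∎

From now on $R$ is a constant, and Lemma 3.3 applies to landscapes too. For normalized models and fixed $I$, we also have

$$\big|\mathcal L_I(y,x)+|I|m_{|I|}(v)\big|\le Y_I(1+|x|+|y|),\qquad cv^2-C\le m_{|I|}(v)\le C(1+v^2),\tag{3.6}$$

where $Y_I$ has bounded moments.

### 3.3. Compactness and shifts of the noise

**Lemma 3.5.** *A normalized sequence of landscapes, or of polygonal models with $\varepsilon\to0$, has a subsequence converging in probability to a landscape.*

**Proof.** By (3.4), a subsequence converges in law, jointly with $\xi$. The limit satisfies (2.1) and (3.5), and the restrictions of $(\xi,\mathcal L)$ to disjoint time intervals are independent.

Conditionally on $\xi$, resample $\mathcal L$ on one interval $J\subset[0,1]$ of length $2^{-j}$. This leaves $W_J$ unchanged. By (3.3), it changes $\mathcal L_{[0,1]}(y,x)$ by $O(2^{-9j/10})$ in $L^2$. The Efron–Stein inequality gives
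$$\mathbb E\operatorname{Var}\big(\mathcal L_{[0,1]}(y,x)\mid\xi\big)\lesssim2^{j}2^{-9j/5}\to0.$$
The same holds for every $I$, so the limit is a function of $\xi$. Joint convergence in law to a function of $\xi$ implies convergence in probability. The remaining properties pass to the limit. ∎

Write $\mathcal L^f$ for the landscape evaluated at $\xi+f$, where $f$ is bounded with compact support. Then $|\mathcal L_I^f-\mathcal L_I|\le\|f\|_{L^1}+2C_*|I|$. A *well* of depth $\Lambda$ and width $\eta$, at $z$ and over $J$, is the shift
$$f(t,x)=\Lambda|J|^{-1}\mathbf 1_J(t)\chi'(x),\qquad\chi(x)=(1-4|x-z|/\eta)_+ .$$
Its *reward* is the function $\mathcal L_J^f-\mathcal L_J+\Lambda\chi(0)$.

**Lemma 3.6.** *Fix $\Lambda,\eta,z$, and let $J\subset[0,1]$. With probability tending to one as $|J|\to0$, uniformly over landscapes and polygonal models, the reward is*

- *at most $\Lambda+1$ everywhere;*
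- *at least $\Lambda-1$ at $(z,z)$;*
- *at most $\Lambda/3+1$ unless both endpoints are within $\eta$ of $z$.*

**Proof.** It suffices to treat polygonal models. The well adds $\Lambda|J|^{-1}\int_J\chi(\gamma)-\Lambda\chi(0)$ to the weight of $\gamma$. Old and new geodesics therefore have deficit at most $\Lambda$ for the old weights.

Suppose that $Y\le|J|^{-1/2}$, and let $P=|x|+|y|$. If $P\le1/|J|$, then (3.3) shows that both geodesics are within $o(1)$ of the chord. If $P>1/|J|$, they are within $CP^{1/10}$ of it. In that case they, and the chord, spend a fraction $O(P^{-9/10})$ of the time in the support of $\chi$.

In both cases the reward is $\Lambda$ times the average of $\chi$ along the chord, up to a uniform $o(1)$. That average is at most $1/3$ if an endpoint is farther than $\eta$ from $z$. ∎

For normalized models, $\mathbb E|\mathcal L_J(z,z)|\lesssim|J|^{1/2}$ for bounded $z$. Thus the weight of a path that rests at $z$ stays bounded in $L^1$ when the partition is refined dyadically down to the interval of a well.

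## 4. Probabilistic tools

Fix two landscapes $\mathcal L,\mathcal L'$. In this section, a geodesic may belong to either of them. Let $K$ be a large power of $2$.

A *box* $B$ consists of an interval $I=[iK^{-n},(i+1)K^{-n}]\subset[0,1]$ and a square of endpoints $[y_0,y_0+|I|)\times[x_0,x_0+|I|)$, with $y_0,x_0\in|I|\mathbf Z$. The *coordinates of $B$* are those of the form (2.2) in which $I=[0,1]$ and $y_0=x_0=0$. The *children* of $I$ are its $K$ equal subintervals. An event or variable attached to $B$ is *local* if it depends only on the noise in $I\times\mathbf R$.

By (3.3) and (3.5), there is a local variable $\varrho_B\ge1$, with $\varrho_B/K$ having uniform stretched exponential tails, such that the following holds in the coordinates of $B$. On $B$ we have $|\Delta_I|,|\Delta_I'|\le\varrho_B$. Every geodesic with endpoints in $B$ stays in $[-\varrho_B,\varrho_B]$, and its slopes on the children differ from its slope on $I$ by at most $\varrho_B$.

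### 4.1. Recurrence of the slope

Call $B$ *bending* if every geodesic with endpoints in $B$ has, on some child, a slope that differs by at least $1/K$ from its slope on $I$.

**Lemma 4.1.** *A box is bending with probability at least $1-CK^2e^{-cK}$.*

**Proof.** Let $\mathcal A$ be the event that no geodesic of a given landscape over $[0,1]$ lies in $[-1,1]$ at all three times $0,\frac12,1$. We may assume that the landscape is normalized. Place a well of width $1$ at $z=3$, over $[\frac12,\frac12+\delta]$. Compare with the path that rests at $3$ during $[\frac12,\frac34]$. Lemma 3.6 gives $\mathbb P(\xi+f\in\mathcal A)\ge\frac12$ for suitable fixed $\Lambda$ and $\delta$. By the Cameron–Martin formula, $\mathbb P(\mathcal A)\ge c$.

Now work in the coordinates of $B$. A geodesic that violates the claim is, at all times $i/K$, within $2/K$ of one of the $(K+1)^2$ lines with endpoints in $K^{-1}\mathbf Z\cap[0,1]$. Along that line, $K/2$ independent rescaled copies of $\mathcal A$ must all fail. ∎

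The next lemma shows that a geodesic cannot remain for long in atypical boxes as one descends through the scales.

**Lemma 4.2.** *There are $K$, $t_0$ and $p_0>0$ with the following property. Given local events $\mathcal G_B$ with $\mathbb P(\mathcal G_B)\ge1-p_0$, there are local variables $\Upsilon_B\ge(100\varrho_B)^4$, with $\mathbb E\Upsilon_B\le C$, such that:*

1. *if $\Upsilon_B\le20t_0$, then $B$ is bending and $\mathcal G_B$ holds;*
2. *if a geodesic with endpoints in $B$ uses the boxes $B_1,\dots,B_K$ over the children, then*
$$\frac1K\sum_i\Upsilon_{B_i}\le t_0+\frac14\Upsilon_B.\tag{4.1}$$

**Proof.** Let $\pi(t)=e^{-(\log t)^2}$, $t_0=K^{10}$ and $p_0=\pi(21t_0)/8$. Let $\Upsilon_B^0=(100\varrho_B)^4$, raised to at least $21t_0$ if $B$ is not bending or $\mathcal G_B$ fails. For large $K$, we have $\mathbb P(\Upsilon_B^0>t)\le\pi(t)/2$ for all $t\ge t_0$. Define
$$\Upsilon_B^{k+1}=\Upsilon_B^0\vee\frac4K\sum_{i=1}^K(Q_i-t_0)_+ ,$$
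where $Q_i$ is the maximum of $\Upsilon^k$ over those boxes on the $i$th child that meet $[-\varrho_B,\varrho_B]^2$ in the coordinates of $B$.

We claim that $\mathbb P(\Upsilon_B^k>t)\le\pi(t)$ for $t\ge t_0$. If $\Upsilon_B^0\le t$, the boxes involved belong to a deterministic set of size at most $CK^3\sqrt t\le t$. If in addition $\Upsilon_B^{k+1}>t$, then either some $Q_i$ exceeds $Kt/8$, or two of them exceed $t_0\vee(t/8)$. Different children carry independent noise. By induction, the probability of this is at most
$$t\,\pi(Kt/8)+t^2\pi(t/8)^2\le\pi(t)/2.$$
This proves the claim. Let $\Upsilon_B$ be the increasing limit of the $\Upsilon_B^k$. ∎

A *zoom* consists of a measurably chosen geodesic over $[0,1]$ with deterministic endpoints, and an independent uniform time. Let $I_n$ be the interval of length $K^{-n}$ containing that time, $B_n$ the box used by the geodesic over $I_n$, and $V_n$ its slope there. In the filtration generated by the whole noise and $I_n$, the process $V_n$ is a martingale. By (4.1), $\mathbb E\Upsilon_{B_n}\le C$.

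Now take two independent zooms, with independent noises. Put $X_n=V_n^1-V_n^2$ and $\Upsilon_n=\Upsilon_{B_n^1}+\Upsilon_{B_n^2}$. We say that they *meet* at level $n$ if $\Upsilon_n\le20t_0$ and $|X_n|\le R_0$.

**Proposition 4.3.** *There is $R_0$, independent of the events $\mathcal G_B$, such that the zooms almost surely meet infinitely often. If $\tau$ is the first meeting and $\sigma\le\tau$ is a bounded stopping time, then*
$$\mathbb E|X_\sigma|\le\mathbb E|X_0|+C.\tag{4.2}$$
*The same holds with the second zoom replaced by a constant slope.*

**Proof.** Let $F(X,\Upsilon)=(X^4+\Upsilon)^{1/4}$, and denote values after one step by primes. Expectations in this proof are conditional on the present level.

The function $F$ is $1$-Lipschitz in $X$, with $\partial_X^2F\le3\Upsilon/F^5$. It is concave in $\Upsilon$, with $\partial_\Upsilon F=1/(4F^3)$. Moreover $|X'-X|\le F/50$, $\mathbb EX'=X$ and $\mathbb E\Upsilon'\le2t_0+\Upsilon/4$. Expanding first in $\Upsilon$ and then in $X$,
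$$\mathbb EF'-F\le\frac{1.07\,\mathbb E\Upsilon'-0.94\,\Upsilon}{4F^3}+\frac{0.001\,\Upsilon}{F^3}\le\frac{t_0-\Upsilon/10}{F^3}.$$

Let $\phi(F)=F+1-F^{-1/2}$, which is concave and satisfies $\phi(F)\ge F\ge|X|$. If $\Upsilon>20t_0$, the drift of $\phi(F)$ is at most $-t_0F^{-3}$.

Suppose instead that $\Upsilon\le20t_0$ and $|X|>R_0$. The first box is bending and both increments have mean zero. Hence $|X'|\ge|X|+K^{-2}$ with probability at least $K^{-2}$. For large $R_0$, this gives $F'\ge F+K^{-2}/2$. Since $\phi''=-\frac34F^{-5/2}$, the drift of $\phi(F)$ is at most $2t_0F^{-3}-c_KF^{-5/2}\le-t_0F^{-3}$.

Thus $\phi(F_{n\wedge\tau})$ is a nonnegative supermartingale, which proves (4.2). It is almost surely bounded, and $\sum_{n<\tau}F_n^{-3}<\infty$. Therefore $\tau<\infty$. The argument can be restarted at any level. ∎

### 4.2. The Liouville theorem

Let $e_J=(\mathcal L_J'-\mathcal L_J)/|J|$ and $f_r=m_r-m_r'$. Along a zoom, let $Z_n$ be the value of $e_{I_n}$ at the endpoints of the geodesic. By (2.1), $Z_n$ is a supermartingale along a geodesic of $\mathcal L$, and a submartingale along a geodesic of $\mathcal L'$. Furthermore,

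$$|Z_n-f_{|I_n|}(V_n)|\le2\varrho_{B_n}.\tag{4.3}$$

Assume for the rest of this section that $f$ is bounded. Then $Z_n$ is bounded in $L^4$. It converges almost surely and in $L^1$, and the expected number of its crossings of any interval is finite.

Fix $\beta_-<\beta_+$. Let $E_B^-(\rho)$ be the event that, in the coordinates of $B$, we have $e_J(y,x)\le\beta_-$ for some child $J$ and some $|y|,|x|\le\rho$. Define $E_B^+(\rho)$ in the same way with $e_J\ge\beta_+$. Given $\rho$ and $p>0$, call $B$ *mixed* if both events have probability at least $p$. This is a deterministic property.

**Lemma 4.4.** *For mixed boxes there are local events $\mathcal S_B$, with $\mathbb P(\mathcal S_B)\ge1-p$, such that along any zoom*
$$\sum_n\mathbb P(B_n\text{ is mixed and }\mathcal S_{B_n}\text{ holds})<\infty.$$

**Proof.** Choose $\beta_-<\beta_-'<\beta_+'<\beta_+$. Work in the coordinates of $B$, and apply the same affine correction to both landscapes so that $m_1(0)=m_1(1)=0$. This does not change $e$. Since $f$ is bounded, Lemma 3.5 shows that the pairs so obtained from mixed boxes have compact closure. On that closure, both closed events $E^\pm(\rho)$ still have probability at least $p$.

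*Step 1: planting both values of $e$.* Let $J_-$ and $J_+$ be the third and seventh children, and fix one pair in the closure. By translation invariance and continuity, there are points $(y_\pm,x_\pm)$ and $\eta>0$ such that both of the following have positive probability:

- $e_{J_-}<\beta_-'$ whenever the endpoints are within $\eta$ of $y_-$ and $x_-$;
- $e_{J_+}>\beta_+'$ whenever the endpoints are within $\eta$ of $y_+$ and $x_+$.

White noise is ergodic under a countable dense group of shifts. So there are finitely many shifts, supported over $J_-\cup J_+$, such that with probability greater than $1-p/4$ one of them makes both statements true. The same data work for all nearby pairs. By compactness, finitely many sets of data serve all mixed boxes.

*Step 2: attracting the geodesic.* Add four wells of depth $\Lambda$ and width $\eta$, at $y_\pm$ and $x_\pm$, over intervals of length $\delta$ just before and just after $J_\pm$.

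Suppose that the original geodesic $\gamma$ uses $B$. Modify it over $I$ to a path $\tilde\gamma$ that rests at these four points during the second, fourth, sixth and eighth children, and has bounded vertices elsewhere. With probability at least $1-p/4$, this loses weight at most $C_1$, uniformly in $\delta$ and in the endpoints in $B$. The shift of Step 1 changes the weight of any path by at most $C_2$.

Let $\gamma^*$ be a geodesic for the shifted noise, with the same global endpoints as $\gamma$. Its old weight is at most that of $\gamma$, and its new weight is at least that of $\tilde\gamma$. By Lemma 3.6, its four rewards add up to at least $4\Lambda-4-C_1-2C_2$. For large $\Lambda$, each reward therefore exceeds $\Lambda/3+1$, and $\gamma^*$ passes within $\eta$ of all four points. We take $\delta$ so small that the conclusion of Lemma 3.6 holds for all four wells with probability at least $1-p/4$.

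Let $\mathcal P_B$ be the event that the geodesic passes within $\eta$ of the four points, with $e_{J_-}<\beta_-'$ and $e_{J_+}>\beta_+'$ along it. We have shown that the shifted noise belongs to $\mathcal P_B$.

*Step 3: counting.* Let $\mathcal S_B$ be the intersection of the three events above with the event that the Cameron–Martin densities of our finitely many shifts are bounded above and below by suitable constants. Then
$$\mathbb P(\gamma\text{ uses }B,\ \mathcal S_B)\le C\,\mathbb P(\mathcal P_B).$$
The event $\mathcal P_B$ locates $\gamma$ at two distinct times, so it holds for a bounded number of boxes over any given $I$.

If it holds for a box over $I_n$, then with conditional probability at least $1/K$, the step from $Z_n$ to $Z_{n+1}$ crosses one of the two halves of $[\beta_-',\beta_+']$. The expected number of such crossings is finite. ∎

**Proof of Theorem 2.2.** Take independent zooms along a geodesic of $\mathcal L$ and a geodesic of $\mathcal L'$, with arbitrary endpoints. We claim that $Z_\infty^1=Z_\infty^2$ almost surely.

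Fix rationals $\beta_-<\beta_+$. Put $\rho_1=(20t_0)^{1/4}$, and define mixed boxes with $\rho=\rho_1+R_0+2$ and $p=p_0/3$. Let $\mathcal G_B$ be the event that

- each of the events $E_B^\pm(\rho_1)$ whose probability is less than $p$ fails, and
- $\mathcal S_B$ holds, if $B$ is mixed.

Suppose that $Z_\infty^1<\beta_-<\beta_+<Z_\infty^2$. At every sufficiently late meeting, $E^-_{B_n^1}(\rho_1)$ and $E^+_{B_n^2}(\rho_1)$ occur. Since $\mathcal G$ holds for both boxes, both events have probability at least $p$. The two boxes have the same size and their slopes differ by at most $R_0+2$. By translation invariance, $B_n^1$ is mixed.

Proposition 4.3 says that this happens infinitely often, and Lemma 4.4 says that this has probability zero. The opposite ordering is excluded in the same way, which proves the claim.

The two limits are independent and equal. They are therefore a constant $c$, which does not depend on the endpoints. The supermartingale gives $e_{[0,1]}\ge c$, and the submartingale gives $e_{[0,1]}\le c$. By scaling and translation, $e_I$ is a constant depending only on $|I|$. By (2.1), these constants agree. ∎

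## 5. Convergence of the approximations

### 5.1. From polygonal limits to $\mathcal B^\lambda$

**Proof of Theorem 2.3.** Let $\mathcal L$ be the limit of models with data $(\varepsilon_n,L_n)$. We apply Theorem 2.2 three times, passing to subsequences by Lemma 3.5.

*Step 1: scale invariance.* Let $\mathcal L'$ be a limit of the models $(2\varepsilon_n,L_n)$. Then $m_r'=m_{r/2}$. By (3.1) and Theorem 2.2, we have $m_r=m_1-c\log_2r$ for a constant $c$.

*Step 2: Galilean invariance.* Fix $w$, and let $\mathcal L'$ be a limit of the models $(\varepsilon_n,L_n(\cdot+w))$. By Step 1,
$$f(v)=m_r(v)-m_r'(v)=m_1(v)-m_1(v+w)$$
does not depend on $r$. Since $v^2/2\kappa-m_1$ is convex, (3.5) gives $|f(v)-f(v')|\le C_w(1+|v-v'|)$.

Let $v_-<v<v_+$ with $v_+-v_-\ge1$, and let $l$ be the affine function that agrees with $f$ at $v_\pm$. Zoom along a geodesic of $\mathcal L$ with $V_0=v$. Let $\tau$ be its first meeting with either of the constant slopes $v_\pm$. Adding the two bounds (4.2) gives
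$$\mathbb E\operatorname{dist}(V_{n\wedge\tau},[v_-,v_+])\le C.$$
The process $Z_n-l(V_n)$ is a supermartingale. By (4.3), it is at least $-C_w$ at time $\tau$. Before that time, it is at least
$$-\sup_{[v_-,v_+]}|f-l|-C_w\big(1+\operatorname{dist}(V_n,[v_-,v_+])\big)-2\varrho_{B_n}.$$
Since $\tau<\infty$, optional stopping gives $f(v)-l(v)\ge-C_w$, uniformly in $v_\pm$. A geodesic of $\mathcal L'$ gives the opposite bound.

Letting $v_\pm\to\pm\infty$, we see that $f$ is at bounded distance from an affine function. After an affine correction of $\mathcal L'$, Theorem 2.2 shows that $f$ is affine. This holds for every $w$, so the continuous function $m_1$ is a quadratic polynomial. After an affine correction, $m_1(v)=v^2/2\lambda$, and (3.5) bounds $\lambda$ above and below.

*Step 3: identification.* Decreasing $\kappa$ if necessary, let $\mathcal L'$ be any limit of models with $L=v^2/2\lambda+c_\varepsilon$, where $c_\varepsilon$ is chosen so that $m_1'(0)=0$. By (2.2) and Step 1, $m_r'(v)=v^2/2\lambda-c'\log_2r$. Thus $f_r=(c'-c)\log_2r$.

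Along the two kinds of geodesics, $\mathbb EZ_n$ is respectively nonincreasing and nondecreasing. By (4.3), this forces $c=c'$. Theorem 2.2 now gives $\mathcal L=\mathcal L'$.

In particular, the quadratic models have only one limit $\mathcal B^\lambda$. The substitution $\gamma\mapsto\lambda^{2/3}\gamma$ gives $c=a\lambda^{1/3}$. Finally $a>0$, because the event $\mathcal A$ in the proof of Lemma 4.1 has positive probability. ∎

### 5.2. The effective coupling

**Proposition 5.1.** *If $G(u)/u^2\to\lambda/2$ as $|u|\to\infty$, then $\lambda_\nu\to\lambda$.*

**Proof.** Let $\mathcal L$ and $\mathcal L'$ be the models with Lagrangian $L$ and steps $2$ and $1$. Write $\mu_n=m'_{2^n}$. On intervals of length $2^n$, the mean of $e$ is $f_n=\mu_{n-1}-\mu_n$. Lemma 3.5 and Theorems 2.2 and 2.3 give the following as $n\to\infty$, uniformly in $v$:

- $f_n(v)=a\big(\mu_n(v+1)+\mu_n(v-1)-2\mu_n(v)\big)^{-1/3}+o(1)$;
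- $f_n(v)$ changes by $o(1)$ under bounded changes of $(n,v)$;
- $e-f_n(v)\to0$ in probability, uniformly on a box of length $2^n$ and slope $v$.

It therefore suffices to show that $f_n(v_n)\to a\lambda^{1/3}$, where $v_n$ minimizes $\mu_n$. Since $L(v)/v^2\to1/2\lambda$, comparison with quadratic Lagrangians gives
$$\mu_n(v)=v^2/2\lambda-a\lambda^{1/3}n+o(v^2+n).$$
Hence $v_n=o(\sqrt n)$. Moreover, for each $\delta>0$, the average of $f_k(0)$ over $n\le k\le(1+\delta)n$ tends to $a\lambda^{1/3}$. It remains to compare $f_n(v_n)$ with these $f_k(0)$. We may assume that $\log_2K$ divides $k-n$.

The results of Section 4.1 apply to polygonal models if the recursion in Lemma 4.2 is stopped at length about $2^{n/2}$. Given $\eta>0$, let $\mathcal G_B$ be the event that $e$ is within $\eta$ of its mean on $B$. Zoom along a geodesic of $\mathcal L$ of length $2^n$ and slope $v_n$, and along a geodesic of $\mathcal L'$ of length $2^k$ and slope $0$. Run the second zoom alone until it reaches length $2^n$. At that point $\mathbb E|X_0|\lesssim\sqrt{\delta n}$. Then run both for $N\asymp n$ steps.

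For small $c$, the process $X^2-c\Upsilon$ has drift bounded below by a positive constant. This follows from bending when $\Upsilon\le20t_0$, and from (4.1) otherwise. Let $\sigma$ be the minimum of $\tau$, $N$ and the first time at which $|X|\ge\rho:=\delta^{1/4}\sqrt n$. The jumps of $X$ are bounded in $L^4$, so $\mathbb E\sigma\lesssim\rho^2+\sqrt N$. Together with (4.2), this gives
$$\mathbb P(\tau>N)\lesssim\sqrt{\delta n}/\rho+\rho^2/N+o(1)\lesssim\delta^{1/4}+o(1).$$

At time $\tau$ we have $|Z^1-Z^2|\le3\eta$. Optional stopping for the supermartingale $Z^1-Z^2$ yields
$$f_n(v_n)-f_k(0)\ge-3\eta-C\delta^{1/8}-o(1).$$
Exchanging the two kinds of geodesics gives the opposite bound. Now let $n\to\infty$, and then $\eta,\delta\to0$. ∎

### 5.3. From the viscous equation to the polygonal model

A primitive of $u$ solves $\partial_th=\nu\partial_x^2h+G(\partial_xh)+\int_0^x\xi$. Let $S_I$ be its solution operator over $I=[s,t]$.

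Let $\beta$ be an auxiliary Brownian motion, with expectation $\mathbf E$. A *control* is a square integrable process $\alpha$, adapted to $\beta$ backward in time. It drives
$$X_r=x-\int_r^t\alpha+\sqrt{2\nu}\,\beta_{t-r}.$$
Let $\Psi^v$ solve $\partial_t\Psi+v\partial_x\Psi=\nu\partial_x^2\Psi+\int_0^x\xi$, with $\Psi^v(s)=0$. For smooth compactly supported $\xi$ and Lipschitz $f$, the verification theorem [10], applied to $h-\Psi^v$, gives

$$S_If(x)=\sup_\alpha\big(\mathcal J_I(x,\alpha)+\mathbf Ef(X_s)\big),\tag{5.1}$$

where
$$\mathcal J_I(x,\alpha)=\Psi^v(t,x)+\mathbf E\int_I\big((v-\alpha_r)\,\partial_x\Psi^v(r,X_r)-L(\alpha_r)\big)\,dr .$$
By Itô's formula, $\mathcal J$ does not depend on $v$ and is additive over time intervals.

Since $G''\ge\kappa$, the function $\frac{2\nu}\kappa\log\sum_ie^{\kappa h_i/2\nu}$ is a supersolution whenever the $h_i$ are solutions. Hence

$$0\le S_I\max_{i\le k}f_i-\max_{i\le k}S_If_i\le\frac{2\nu}\kappa\log k.\tag{5.2}$$

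For white noise, $\partial_x\Psi^v$ is the usual stochastic convolution. Its smooth approximations converge uniformly after division by $(1+|x|)^{1/4}$. Near-optimal controls satisfy $\mathbf E\int\alpha^2\le C(1+|x|)$, with a random constant depending on $\nu$. So the classical solutions converge to (5.1). The properties above, including the semigroup property, pass to the limit.

In what follows $\varepsilon\le\nu<2\varepsilon$, and the polygonal models $\mathcal L$ with step $\varepsilon$ are normalized. The symbols $o(1)$ and $O(1)$ denote random variables, not depending on $x$, $y$ or $\alpha$, that respectively tend to zero and stay bounded in probability as $\nu\to0$.

**Lemma 5.2.** *There is $C_*=C_*(\kappa)$ such that the following holds for each dyadic $I$ and each $A>0$.*

1. *Every control satisfies*
$$\mathcal J_I(x,\alpha)\le\mathbf E\mathcal L_I(X_s,x)+C_*|I|+o(1)(1+x^2+\mathbf EX_s^2).$$
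2. *For all $x,y$, there is a control with $\mathbf E|X_s-y|^2\lesssim\nu^A$ and*
$$\mathcal J_I(x,\alpha)\ge\mathcal L_I(y,x)-C_*|I|-o(1)(1+|x|+|y|).$$

**Proof.** Rescale so that $\varepsilon=1$ and $I=[0,N]$.

*One step.* Consider the interval $[0,1]$, integers $j$ and $v$, and the segment $\ell$ from $j-v$ to $j$. Let $M\ge1$ be the smallest bound, over $x,y,z$ and $r\in[0,1]$, for the three quantities
$$|\Psi^v(1,x)-W(j-v,j)|-|x-j|,\qquad|\partial_x\Psi^v(r,z)|^2-|z-\ell(r)|,$$
$$|W(y,x)-W(j-v,j)|-|y-j+v|-|x-j|.$$
By (2.2), the law of $M$ does not depend on $j$ or $v$. It has an exponential moment. Put $\mathcal E=\int_0^1(\alpha-v)^2$. Since $\sup|X-\ell|\le|x-j|+\sqrt{\mathcal E}+2\sup|\beta|$, Young's inequality gives, for every $\eta>0$,

$$\Big|\mathcal J_{[0,1]}(x,\alpha)+\mathbf E\int_0^1L(\alpha)-W(j-v,j)\Big|\le\eta\,\mathbf E\mathcal E+C_\eta(M+|x-j|).\tag{5.3}$$

*Proof of 1.* Let $\bar X$ be the polygon with vertices $x_k=X_k$, and let $d$ be its deficit. On $[k,k+1]$, apply (5.3) with $j=\lfloor x_{k+1}\rfloor$ and $v_k=\lfloor x_{k+2}\rfloor-\lfloor x_{k+1}\rfloor$. Both are known when this backward step begins. Take $v_{N-1}=0$, and set $q_N=x_N-x_{N-1}$.

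Let $\bar\alpha_k$ be the average of $\alpha$ on the step, let $\mathcal O_k=\int(\alpha-\bar\alpha_k)^2$, and let $\omega_k=\bar\alpha_k-(x_{k+1}-x_k)$ be the Brownian increment. Then
$$\int_k^{k+1}L(\alpha)\ge L(\bar\alpha_k)+\tfrac\kappa2\mathcal O_k,\qquad\mathcal E_k\le\mathcal O_k+C(q_{k+1}^2+\omega_k^2+1).$$
Since $\mathbf E[L'(v_k)\omega_k]=0$, Taylor's formula gives
$$\mathbf EL(x_{k+1}-x_k)\le\mathbf EL(\bar\alpha_k)+\eta\,\mathbf E\mathcal E_k+C_\eta.$$
Sum over $k$ and bound $\sum M_k$ by Lemma 3.1. For small $\eta$ the terms $\mathcal O_k$ are absorbed, and we obtain
$$\mathcal J_I(x,\alpha)\le\mathbf E\Big[\mathcal L_I(x_0,x)-d+C\eta\sum_{k=1}^Nq_k^2+C_\eta N_*\Big].$$
By Lemma 3.2, $\sum_{k<N}q_k^2\lesssim d+N_*$. Summing the slope bounds of Lemma 3.3 over the scales gives, with probability tending to one,
$$q_N^2\lesssim d+N^{1/2}\big(1+(x_0/N)^2+(x_N/N)^2\big).$$
For small $\eta$, the term $-d$ absorbs all other occurrences of $d$. Undoing the rescaling proves part 1.

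*Proof of 2.* Let $\gamma$ be a polygonal geodesic from $y$ to $x$. Take
$$\alpha=\dot\gamma+\theta\,(X-\gamma),\qquad\theta(r)=1\vee(r+N^{-A})^{-1}.$$
Then $\zeta=X-\gamma$ is centered and $\mathbf E\zeta_r^2\le2\nu/\theta(r)$. Hence
$$\mathbf E\int L(\alpha)-\int L(\dot\gamma)\lesssim\int\theta^2\,\mathbf E\zeta^2\lesssim N+A\log N.$$
Apply (5.3) with $\eta=1$ on each step, using the segment from $\lfloor\gamma_k\rfloor$ to $\lfloor\gamma_{k+1}\rfloor$. By Lemmas 3.1 and 3.2, the errors add up to at most $C(N_*+A\log N)$. ∎

**Proposition 5.3.** *Suppose that the polygonal models converge to $\mathcal B^\lambda$ along a sequence $\nu\to0$. Along a subsequence, there is a landscape $\mathcal K$ with $|\mathcal K_I-\mathcal B_I^\lambda|\le C_*|I|$ and the following property. For dyadic $t$, $S_{[0,t]}h_0$ converges locally uniformly, in probability, to the function obtained from $h_0$ by composing the operators $f\mapsto\max_y(f(y)+\mathcal K_I(y,\cdot))$.*

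**Proof.** *Step 1: comparison of operators.* Let $f$ be Lipschitz, and let $g$ be $f$ or its image under finitely many consecutive $S_J$. The weighted Hölder norms of the stochastic convolution are polynomial in $1/\nu$. Using the same control from two starting points in (5.1), we get the crude bound
$$|g(x+z)-g(x)|\le O(1)\,\nu^{-C}(1+|x|+|z|)\,|z|^{1/4}.$$
For large $A$, we can thus replace $\mathbf Eg(X_s)$ by $g(y)$ when using the control in part 2 of Lemma 5.2. That lemma and (3.6) then give, by induction on the number of intervals,

$$|g|\le O(1)(1+|x|)+o(1)x^2,\qquad|S_Ig-T_I^\lambda g|\le C_*|I|+o(1)(1+x^2).\tag{5.4}$$

They also show that near-optimal controls satisfy $\mathbf EX_s^2\le O(1)(1+x^2)$. Hence $S_I$ is Lipschitz on such functions for the norm $\|g\|=\sup_x|g(x)|/(1+x^2)$. Asymptotically, its Lipschitz constant depends on the functions only through their linear growth bounds.

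*Step 2: the limiting operators.* Apply (5.4) on the last subinterval of $I$ of length $\delta$. It shows that $S_If$ is within $C_*\delta+o(1)$, in this norm, of a tight family. As $\delta$ is arbitrary, $S_If$ is tight.

Take a countable set of Lipschitz functions that contains $h_0$ and the rational piecewise affine functions, and is closed under maxima. Along a subsequence, all the $S_If$ converge jointly in law with $\xi$. By Step 1, the limits extend to operators $\bar S_I$ on continuous functions of linear growth. These operators are monotone, commute with constants, compose correctly, and satisfy $|\bar S_If-T_I^\lambda f|\le C_*|I|$. By (5.2), they preserve finite maxima.

*Step 3: the kernel.* Define the upper semicontinuous function
$$\mathcal K_I(y,x)=\inf_f\big(\bar S_If(x)-f(y)\big).$$
The same formula recovers $\mathcal B_I^\lambda$ from $T_I^\lambda$, so $|\mathcal K_I-\mathcal B_I^\lambda|\le C_*|I|$. By definition, $\bar S_If(x)\ge\max_y(f(y)+\mathcal K_I(y,x))$.

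For the converse, fix $x$ and $\eta>0$. For each $y$, choose $f_y$ with $f_y(y)>f(y)$ and $\bar S_If_y(x)\le f(y)+\mathcal K_I(y,x)+\eta$. Finitely many of the $f_y$ dominate $f$ on $[-P,P]$. Outside this interval, $f$ is dominated by $f-(P-|\cdot|)_+$. By comparison with $T_I^\lambda$, the image of the latter function at $x$ tends to $-\infty$ as $P\to\infty$. Since $\bar S_I$ preserves finite maxima, $\mathcal K_I$ is its kernel.

An upper semicontinuous kernel is determined by its operator, so $\mathcal K$ satisfies (2.1). Replacing $\mathcal K$ by $\mathcal B^\lambda$ on the first and last subintervals of length $\delta$ gives a continuous function within $2C_*\delta$ of $\mathcal K_I$. Hence $\mathcal K_I$ is continuous.

Finally, $\mathcal K$ inherits (3.5) from $\mathcal B^\lambda$, and the restrictions of $(\xi,\mathcal K)$ to disjoint time intervals are independent. The proof of Lemma 3.5 shows that $\mathcal K_I$ is a function of the noise in $I\times\mathbf R$. The convergence therefore holds in probability, and covariance under translations passes to the limit. So $\mathcal K$ is a landscape. ∎
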